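\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{\bf Pointwise comparison results for elliptic equations with absorption terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the pointwise comparison of Talenti can be made with the absorption terms retained, at full strength, in the symmetrized problem. If $u$ solves $-\Delta u+bu=1$ or $-\Delta u+|\nabla u|^q=1$, with $b>0$ and $1\le q\le2$, in a bounded open subset of $\R^n$ and vanishes on the boundary, then its Schwarz rearrangement lies below the solution of the same equation in the ball of equal measure. The result holds in every dimension, with no geometric assumption, and for a class of convex Hamiltonians. It follows from a new isoperimetric inequality, a special case of which says that balls minimize the norm of the trace operator from $H^1$ to $L^1$ among smooth sets of given measure. The proof uses hulls minimizing the perimeter plus a multiple of the volume, together with the Minkowski inequality.
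\end{abstract}

\tableofcontents

\section{Introduction and main results}

In what follows $n\ge2$, and $\Omega$ is a non-empty bounded open subset of $\R^n$. We write $B_r$ for the open ball of center $0$ and radius $r$, $S(r)$ for the area of $\partial B_r$, and $\Omega^*$ for the ball centered at $0$ with $|\Omega^*|=|\Omega|$. For a measurable function $u$ on $\Omega$, $u^*$ is the Schwarz rearrangement of $u^+$, that is, the radially nonincreasing function on $\Omega^*$ which is equimeasurable with $u^+$. We say that $u$ is a subsolution of $-\Delta u+G(u,\nabla u)=f$ in $\Omega$ if $u\in H^1_0(\Omega)$ and
$$\int_\Omega\nabla u\cdot\nabla\zeta+\int_\Omega G(u,\nabla u)\,\zeta\le\int_\Omega f\zeta\quad\hbox{for all nonnegative }\zeta\in H^1_0(\Omega)\cap L^\infty(\Omega).$$

Talenti's theorem \cite{Ta} asserts that $u^*\le v$ when $-\Delta u\le f$ in $\Omega$, $-\Delta v=f^*$ in $\Omega^*$, $f\ge0$, and both functions vanish on the boundary. When the equation also contains an absorption term, such as $bu$ or $|\nabla u|^q$ on the left-hand side, the pointwise inequality is classically obtained by removing that term from the symmetrized problem. Much is lost in this way. For $-\Delta u+bu=1$ in a large domain, $u$ stays below $1/b$, while the comparison function is of order $|\Omega|^{2/n}$. Our aim is to prove the pointwise inequality with the same equation in $\Omega$ and in $\Omega^*$. Zero-order and first-order absorption terms are considered in turn.

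\subsection{Absorption by a zero-order term}

\begin{theo}\label{th1}
Let $a\ge0$, $b>0$ and $f>0$ be constants. Let $u$ be a subsolution of
\begin{equation}\label{eq1}
-\Delta u+a|\nabla u|+bu=f
\end{equation}
in $\Omega$, and let $v$ be the radially decreasing solution of \eqref{eq1} in $\Omega^*$ which vanishes on $\partial\Omega^*$. Then
$$u^*\le v\quad\hbox{in }\Omega^*.$$
\end{theo}

We compare this with earlier results in the model case $a=0$. When $bv$ is kept in the symmetrized problem, the classical conclusion is the comparison of concentrations $\int_{B_r}u^*\le\int_{B_r}v$; see D\'iaz \cite{Di}, Trombetti and V\'azquez \cite{TV}, and Alvino, Lions and Trombetti \cite{ALT}. It controls $\int_\Omega\Psi(u^+)$ for convex nondecreasing $\Psi$. Theorem~\ref{th1} does so for every nondecreasing $\Psi$, and in particular it bounds the measure of each level set sharply.

The starting point of the present work is the paper of Hamel and Russ \cite{HR}. In their Theorem~1.5 they obtain a pointwise comparison, for a large class of semilinear equations, with a radial problem that does contain a zero-order term $\hat\delta v$. Their coefficient $\hat\delta>0$ depends on $\Omega$ and on the solution $u$, and they point out that the result is new even for constant data. Theorem~\ref{th1} shows that for $-\Delta u+bu=f$ one can take $\hat\delta=b$. This is optimal, since $u=v$ when $\Omega=\Omega^*$.

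The results just quoted allow a variable source and any principal part $-\dv(A(x)\nabla)$ with $A\ge{\rm Id}$. Neither can be allowed in Theorem~\ref{th1}. This is elementary, and it is the reason why integral comparisons are used in this setting.

\begin{pro}\label{pro1}
Let $b>0$ and $\Omega=\Omega^*$, and impose zero boundary values. In each of the following cases, $u^*>v$ at all points of $\Omega^*$ close enough to $\partial\Omega^*$.
\begin{itemize}
\item[\rm(i)] $-\dv(\Lambda\nabla u)+bu=1$ and $-\Delta v+bv=1$, where $\Lambda\ge1$ is smooth, radial, equal to $1$ near $\partial\Omega^*$, and $\Lambda\not\equiv1$.
\item[\rm(ii)] $-\Delta u+bu=f$ and $-\Delta v+bv=f^*$, where $f\in C(\overline{\Omega^*})$ is positive, radial, and $f\not\equiv f^*$.
\end{itemize}
\end{pro}

By (i), Theorem~\ref{th1} cannot follow from the usual level set inequalities alone, since these hold for all $A\ge{\rm Id}$.

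\subsection{Absorption by a gradient term}

We consider Hamiltonians $H\in C^1([0,\infty))$ such that
\begin{equation}\label{hyp}
\left\{\begin{array}{l}
H(0)=0,\quad H\not\equiv0,\quad H'\hbox{ is nonnegative and nondecreasing},\\[3pt]
\xi\mapsto H'(\xi)/\xi\hbox{ is nonincreasing in }(0,\infty).
\end{array}\right.
\end{equation}
Such an $H$ is convex and increasing, and it grows at most quadratically. The class contains the powers $\xi^q$ with $1\le q\le2$, and it is stable under positive linear combinations.

\begin{theo}\label{th2}
Assume \eqref{hyp}, and let $f>0$ be a constant. Let $u$ be a subsolution of
\begin{equation}\label{eq2}
-\Delta u+H(|\nabla u|)=f
\end{equation}
in $\Omega$, and let $v$ be the radially decreasing solution of \eqref{eq2} in $\Omega^*$ which vanishes on $\partial\Omega^*$. Then $u^*$ is Lipschitz continuous and
$$u^*\le v\ \hbox{ in }\Omega^*,\qquad|\nabla u^*|\le|\nabla v|\ \hbox{ a.e. in }\Omega^*.$$
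\end{theo}

Theorem~\ref{th1} will be deduced from the case $H(\xi)=\xi^2+a\xi$. Gradient terms of the opposite sign, which act as sources, are treated in \cite{ALT,HR}. For the absorbing sign we know of no earlier pointwise result in which the term is retained. Applied to $-\eps\Delta u+|\nabla u|=1$, Theorem~\ref{th2} is a viscous form of the Brunn--Minkowski inequality for inner parallel sets, which is the corresponding statement for the distance to $\partial\Omega$.

As in \cite{HR}, the comparison improves by a factor when the domain is not a ball. For sharp stability in Talenti's original inequality, see \cite{ALM}.

\begin{theo}\label{th3}
In Theorem~$\ref{th1}$ or Theorem~$\ref{th2}$, assume that $\Omega$ is of class $C^2$ and is not a ball. Assume also that $u\in W^{2,p}(\Omega)$ for some $p>n$, that $u>0$ in $\Omega$, and that $\nabla u\ne0$ on $\partial\Omega$. Then $(1+\eta)\,u^*\le v$ in $\Omega^*$ for some $\eta>0$, which may depend on $u$.
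\end{theo}

\subsection{An isoperimetric inequality for traces}

These results rest on a geometric inequality, Theorem~\ref{thgeo} below. When $H(\xi)=\xi^2$ it reads as follows.

\begin{theo}\label{th4}
For $b>0$ and a bounded open set $\Omega$ of class $C^2$, let
$$T(\Omega;b)=\sup_{\phi\in H^1(\Omega)\setminus\{0\}}\ \frac{\big(\int_{\partial\Omega}|\phi|\big)^2}{\int_\Omega\big(|\nabla\phi|^2+b\,\phi^2\big)}.$$
Then $T(\Omega;b)\ge T(\Omega^*;b)$, with equality only if $\Omega$ is a ball.
\end{theo}

This quantity is the boundary torsional rigidity of Brasco, Gonz\'alez and Ispizua \cite{BGI}, who estimated it for simply connected planar sets and for convex sets. The analogous statement for the trace in $L^2(\partial\Omega)$ is false for large $b$, by the counterexample of Freitas and Krej\v ci\v r\'ik \cite{FK} for the Robin eigenvalue with negative parameter. See \cite{GKP,Zh} for recent work on that eigenvalue.

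In the plane, our proof is an application of the method of parallel coordinates \cite{PW,SzN}. The difficulty lies in dimensions $n\ge3$, where the inner parallel sets of a domain can have a much larger perimeter than the domain itself. We use instead the parallel sets of a hull which minimizes the perimeter plus $h$ times the volume. For $h=0$ this is the outward minimizing hull, as used by Huisken and Ilmanen \cite{HI}, and we rely on the Minkowski inequality of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}. The monotonicity of such minimizers with respect to $h$ and to inclusion is a standard tool \cite{BGT,Ch}. The main new points are the growth estimate of Proposition~\ref{progrowth} and the choice of $h$ in Lemma~\ref{lemh}. That choice lets the volume added by the hull pay for both of the errors which the hull creates.

\begin{rem}
We do not know whether Theorem~\ref{th1} holds for $a<0$, or for a nonlinear zero-order term. Thus our results do not contain those of \cite{HR}, which cover gradient terms of the other sign and variable coefficients.
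\end{rem}

\noindent{\bf Outline of the paper.} Section~\ref{sec2} contains the inequalities for hulls. They are applied in Section~\ref{sec3} to the isoperimetric inequality and to Theorem~\ref{th4}. Theorems~\ref{th1}, \ref{th2} and~\ref{th3} are proved in Section~\ref{sec4}, and Proposition~\ref{pro1} in the appendix.

\section{Inequalities for hulls and their parallel sets}\label{sec2}

In this section all sets are bounded and measurable, and inclusions are understood up to null sets. We denote by $P$ the perimeter, and refer to \cite{Ma} for its standard properties.

\subsection{Definitions of the hulls}

For $h\ge0$ and a set $A$, let
$$P_h(A)=\min\big\{P(E)+h|E|;\ E\supset A\big\}.$$
Intersecting $E$ with a ball containing $A$ does not increase its perimeter, so the minimum is attained by compactness. Let $A^h$ be a minimizer of least measure. The inequality
\begin{equation}\label{submod}
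P(E\cap E')+P(E\cup E')\le P(E)+P(E')
\end{equation}
shows that the intersection of two minimizers is a minimizer. Hence $A^h$ is contained in every minimizer. It follows that $(A+z)^h=A^h+z$ for $z\in\R^n$, and that $(A^h)^h=A^h$. Moreover
\begin{equation}\label{mono}
A\subset A',\quad h\ge h'\quad\Longrightarrow\quad A^h\subset(A')^{h'}.
\end{equation}
Indeed, let $E=A^h$ and $E'=(A')^{h'}$. We have $h|E\cap E'|+h'|E\cup E'|\le h|E|+h'|E'|$, and $E\cup E'$ is a competitor for $E'$. So \eqref{submod} shows that $E\cap E'$ is a minimizer for $P_h(A)$.

The function $h\mapsto P_h(A)$ is concave and Lipschitz continuous, and its derivative equals $|A^h|$ wherever it exists. Thus
\begin{equation}\label{derh}
P_h(A)=P_0(A)+\int_0^h|A^k|\,dk.
\end{equation}

For a set $G$ and $\delta\ge0$, we define
$$d_G(x)=\sup\big\{r\ge0;\ |(x+B_r)\setminus G|=0\big\},\qquad G_\delta=\{d_G>\delta\}.$$
The set $G_0$ is open and contained in $G$, and $d_G$ is the distance to its complement. In particular $|\nabla d_G|=1$ a.e. in $G_0$, and $\{d_G=\delta\}$ is a null set for each $\delta>0$. By the co-area formula,
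\begin{equation}\label{coarea}
\int_{G_0}\zeta(d_G)\,dx=\int_0^\infty\zeta(\delta)\,P(G_\delta)\,d\delta
\end{equation}
for every bounded Borel function $\zeta$.

\begin{lem}\label{lemerosion}
Let $h\ge0$.
\begin{itemize}
\item[\rm(i)] If $\eps>0$ and $A+z\subset A'$ for all $|z|\le\eps$, then $A^h\subset((A')^h)_\eps$.
\item[\rm(ii)] If $U$ is open and $E=U^h$, then $E=E_0$ and $(E_\delta)^h=E_\delta$ for all $\delta\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{mono}, $A^h+z\subset(A')^h$ for all $|z|\le\eps$. By Fubini's theorem, $d_{(A')^h}\ge\eps$ a.e. in $A^h$.

(ii) For $\delta>0$, part (i) with $A=E_\delta$ and $A'=E$ gives $(E_\delta)^h\subset E_\delta$, so these sets are equal. Therefore $P(E_\delta)+h|E_\delta|=P_h(E_\delta)\le P_h(E)=P_h(U)$. Letting $\delta\to0$, we get $P(E_0)+h|E_0|\le P_h(U)$. Since $U\subset E_0\subset E$, it follows that $E_0=E$.
\end{proof}

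From now on, the hull $E$ of an open set $U$ is identified with the open set $E_0$, which contains every point of $U$.

\subsection{Growth of the excess of perimeter}

\begin{pro}\label{progrowth}
Let $U$ be open, $h\ge0$ and $E=U^h$. Then $D(\delta)=P(E_\delta)-P_0(E_\delta)$ satisfies
$$0\le D(\delta)\le D(0)\,e^{h\delta}\quad\hbox{for all }\delta\ge0.$$
\end{pro}

\begin{proof}
By Lemma~\ref{lemerosion}(ii) and \eqref{derh},
\begin{equation}\label{Dformula}
D(\delta)+h|E_\delta|=\int_0^h|(E_\delta)^k|\,dk.
\end{equation}
Fix $\delta\ge0$, $\eps>0$ and $k\in(0,h)$, and set $G=(E_\delta)^k$. By Lemma~\ref{lemerosion}(i), we have $E_{\delta+\eps}\subset(E_{\delta+\eps})^k\subset G_\eps$. Hence $P(G_s)\ge P_0(E_{\delta+\eps})$ for $0<s<\eps$, and \eqref{coarea} gives
$$|(E_\delta)^k|-|(E_{\delta+\eps})^k|\ge|G_0|-|G_\eps|=\int_0^\eps P(G_s)\,ds\ge\eps\,P_0(E_{\delta+\eps}).$$
We integrate in $k$, and use \eqref{Dformula} and \eqref{coarea} to obtain
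$$D(\delta+\eps)-D(\delta)\le h\int_\delta^{\delta+\eps}P(E_s)\,ds-h\,\eps\,P_0(E_{\delta+\eps}).$$
The function $s\mapsto P_0(E_s)$ is monotone, hence Riemann integrable. Summing over finer and finer subdivisions of $[0,\delta]$ therefore yields $D(\delta)\le D(0)+h\int_0^\delta D$. Since $0\le D\le P_h(U)$, Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The case $h=0$}

We use the extended Minkowski inequality of \cite{AFM}. Let $n\ge3$, let $G$ be a bounded open set with smooth boundary, and let $\kappa$ be the sum of the principal curvatures of $\partial G$. Then
\begin{equation}\label{mink}
\int_{\partial G}|\kappa|\,d\Hn\ge S'(\rho),\qquad\hbox{where }S(\rho)=P_0(G).
\end{equation}
In \cite{AFM}, the inequality is written with the perimeter of the strictly outward minimizing hull of $G$, which is a competitor for $P_0(G)$. The next result is an integrated form of \eqref{mink} which needs no regularity.

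\begin{pro}\label{promink}
Let $n\ge3$, let $U$ be open and non-empty, let $K=U^0$, and define $R>0$ by $P(K)=S(R)$. Then $P(K_\delta)\le S(R-\delta)$ for $0\le\delta<R$, and $K_R$ is empty.
\end{pro}

\begin{proof}
Write $d=d_K$. By Lemma~\ref{lemerosion}(ii), $P(K_s)=P_0(K_s)$ for all $s\ge0$. So the function $\rho$ defined by $S(\rho(s))=P(K_s)$ is nonincreasing.

The function $d$ is semiconcave locally in $K_0$. Hence it has a second-order Taylor polynomial $Q$ at almost every point $x_0\in K_0$, with $|\nabla d(x_0)|=1$. We claim that at such a point
\begin{equation}\label{superh}
D^2d\,(\nabla d,\nabla d)=0\quad\hbox{and}\quad\Delta d\le0.
\end{equation}
The equality holds because $d$ is affine on a segment joining $x_0$ to a nearest point of $\{d=0\}$. Suppose that $\Delta d(x_0)>0$, and let $s=d(x_0)$. If $\eta>0$ and then $r>0$ are small, the function $\psi=Q-2\eta|x-x_0|^2$ has the following properties in the closure of $B=x_0+B_r$:
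$$d\ge\psi+\eta|x-x_0|^2,\qquad\nabla\psi\ne0,\qquad\dv Y<0\ \hbox{ for }Y=-\nabla\psi/|\nabla\psi|.$$
For $0<\theta<\eta r^2/2$, let $G=\{x\in B;\ \psi(x)>s-\theta\}$. Then $G\setminus K_s$ is relatively compact in $B$, and it has positive measure since $\nabla d(x_0)\neq0$. Choose $\theta$ so that $\{\psi=s-\theta\}$ meets the reduced boundary of $K_s$ in an $\Hn$-null set. As $Y$ is the outward unit normal to $G$ in $B$, the divergence theorem gives
$$P(K_s\cup G)-P(K_s)\le\int_{G\setminus K_s}\dv Y<0.$$
This contradicts $P(K_s)=P_0(K_s)$, and \eqref{superh} is proved.

Let $d_\eps$ be the standard mollification of $d$, and let $0\le\chi\in C^\infty_c(0,\infty)$. For a.e. $s>0$, the set $\{d_\eps>s\}$ is smooth, and it contains $K_{s+\eps}$. Where $\nabla d_\eps\ne0$, put $\nu=\nabla d_\eps/|\nabla d_\eps|$. The mean curvature of the level sets satisfies $|\nabla d_\eps|\,\kappa=-\Delta d_\eps+D^2d_\eps(\nu,\nu)$. Since $|\kappa|=\kappa+2\kappa^-$, we have
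$$|\nabla d_\eps|\,|\kappa|\le-\Delta d_\eps+\omega_\eps,\qquad\omega_\eps=\big(D^2d_\eps(\nu,\nu)\big)^++2\big(\Delta d_\eps-D^2d_\eps(\nu,\nu)\big)^+.$$
Where $\nabla d_\eps=0$, we set $\omega_\eps=0$ and note that $\Delta d_\eps=0$ a.e. there.

By semiconcavity, $D^2d_\eps\le C\,{\rm Id}$ on the support of $\chi(d_\eps)$ for all small $\eps$, so $\omega_\eps$ is uniformly bounded on this support. Also $\nabla d_\eps\to\nabla d$ and $D^2d_\eps\to D^2d$ a.e. in $K_0$ (see \cite[Section 6.4]{EG}). Hence $\omega_\eps\to0$ a.e. in $K_0$, by \eqref{superh}. Now \eqref{mink}, the co-area formula and an integration by parts give
$$\int_0^\infty\chi(s)\,S'(\rho(s+\eps))\,ds\le\int_{\R^n}\chi(d_\eps)\,(-\Delta d_\eps+\omega_\eps)=\int_{\R^n}\chi'(d_\eps)\,|\nabla d_\eps|^2+o(1).$$
Letting $\eps\to0$ and using \eqref{coarea}, we find that $\int\chi\,S'(\rho)\le\int\chi'\,S(\rho)$. In other words, $(S\circ\rho)'\le-S'(\rho)$ in the sense of distributions. Thus $\rho'\le-1$ a.e. on $\{\rho>0\}$. As $\rho$ is nonincreasing and $\rho(0)=R$, we get $\rho(\delta)\le R-\delta$ whenever $\rho(\delta)>0$. Both assertions follow.
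\end{proof}

\subsection{A lower bound for boundary integrals}

\begin{pro}\label{probdry}
Let $U$ be an open set of class $C^2$, $h\ge0$, $E=U^h$ and $d=d_E$. Assume that $d\le R$. If $\varphi\in C^1([0,R])$ is nonnegative and nondecreasing, then
$$\int_{\partial U}\varphi(R-d)\,d\Hn\ge\varphi(R)\,P(E)+\int_{E\setminus U}(h\varphi-\varphi')(R-d)\,dx.$$
\end{pro}

\begin{proof}
Let $Z=E\setminus U$ and $0<\delta<R$. The set $U\cup E_\delta$ is a competitor for $P_h(U)$. Its topological boundary lies in $(\partial U\cap\{d\le\delta\})\cup(Z\cap\{d=\delta\})$. Therefore
$$\Hn(\partial U\cap\{d\le\delta\})+\Hn(Z\cap\{d=\delta\})\ge P(E)+h\,|Z\cap\{d\le\delta\}|.$$
Using $U$ itself as a competitor, we also have $\Hn(\partial U)\ge P(E)+h|Z|$. We integrate the first inequality against $\varphi'(R-\delta)\,d\delta$ over $(0,R)$, and add $\varphi(0)$ times the second. The result follows from the identity
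$$\varphi(R-d)=\varphi(0)+\int_0^R\varphi'(R-\delta)\,\mathbf 1_{\{d\le\delta\}}\,d\delta$$
and from the co-area formula in $Z$.
\end{proof}

\section{The isoperimetric inequality}\label{sec3}

In this section $H$ satisfies \eqref{hyp} and is normalized by $H(1)=1$. We set
$$F=1-H,\qquad m=H'(1)>0.$$
For a bounded open set $U$ of class $C^2$, define
$$T_H(U)=\sup_\phi\Big(2\int_{\partial U}\phi-\int_U\mathcal L[\phi]\Big),\qquad\mathcal L[\phi]=\sup_{\xi\ge0}\big(\phi^2F(\xi)+2\,\phi\,|\nabla\phi|\,\xi\big),$$
where $\phi$ ranges over the positive Lipschitz functions on $\overline U$. The link with equation \eqref{eq2} is the following variant of Picone's inequality.

\begin{lem}\label{lempicone}
Let $X\in W^{1,1}(U,\R^n)\cap C(\overline U,\R^n)$ satisfy $\dv X\le F(|X|)$ a.e. in $U$, and $X\cdot\nu>0$ on $\partial U$, where $\nu$ is the outward unit normal. Then
$$\int_{\partial U}\frac1{X\cdot\nu}\ge T_H(U).$$
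\end{lem}

\begin{proof}
We have $1/(X\cdot\nu)\ge2\phi-\phi^2X\cdot\nu$ on $\partial U$, and
$$\int_{\partial U}\phi^2X\cdot\nu=\int_U\big(\phi^2\dv X+2\phi\,\nabla\phi\cdot X\big)\le\int_U\mathcal L[\phi].\qedhere$$
\end{proof}

Let $g$ be the solution of
\begin{equation}\label{ode}
g'+\frac{n-1}r\,g=F(g)\ \hbox{ for }r>0,\qquad g(0)=0.
\end{equation}
The radial solution of \eqref{eq2} in $B_R$ with $f=1$ is $v(x)=\int_{|x|}^Rg$. We set
$$\Phi(r)=\frac{S(r)}{g(r)}.$$

\begin{theo}\label{thgeo}
If $U$ is a bounded open set of class $C^2$ and $|U|=|B_{R_0}|$ with $R_0>0$, then $T_H(U)\ge\Phi(R_0)$. Equality holds if and only if $U$ is a ball.
\end{theo}

The proof is given in Section~\ref{sec31}. Two lemmas about functions of one variable are stated along the way and proved in Section~\ref{sec32}.

\subsection{Proofs of Theorems~\ref{thgeo} and~\ref{th4}}\label{sec31}

\subsubsection*{Step 1: the radial weights}

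\begin{lem}\label{lemg}
In $(0,\infty)$ one has $0<g<1$ and $g'>0$, the function $\Phi$ is increasing, and $\Phi(r)/|B_r|$ is decreasing. If $n\ge3$, then in addition
\begin{equation}\label{gbounds}
g(r)\ge1-\frac{n-1}{m\,r}\qquad\hbox{and}\qquad\Phi'(r)>\frac{n-1}r\,S(r).
\end{equation}
\end{lem}

The function $k(r)=H'(g(r))$ is continuous and nondecreasing, and $0\le k\le m$. Given $R>0$, we define on $[0,R]$
$$\varphi(r)=\frac1{g(R)}\exp\Big(-\frac12\int_r^Rk\Big),\qquad\ell=\varphi^2\,\big(F(g)+kg\big).$$
Since $F$ is concave and $F'(g)=-k$,
\begin{equation}\label{legendre}
F(g)+kg=\max_{\xi\ge0}\big(F(\xi)+k\xi\big).
\end{equation}
As $2\varphi'=k\varphi$, it follows that for every $1$-Lipschitz function $d:\overline U\to[0,R]$,
\begin{equation}\label{test}
T_H(U)\ge2\int_{\partial U}\varphi(R-d)-\int_U\ell(R-d).
\end{equation}
By \eqref{ode} we have $(S\varphi^2g)'=S\ell$, so that
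\begin{equation}\label{ball}
\int_0^RS\,\ell=\Phi(R)=\varphi(R)\,S(R).
\end{equation}
For $U=B_R$, the choice $d=R-|x|$ gives $T_H(B_R)\ge\Phi(R)$. Lemma~\ref{lempicone} with $X=g(|x|)\,x/|x|$ gives the reverse inequality. So equality holds for balls.

\subsubsection*{Step 2: the case $n=2$}

Assume first that $U$ is connected. Let $\widetilde U\supset U$ be the simply connected domain enclosed by the outer component of $\partial U$, and let $2\pi R$ be the length of $\partial\widetilde U$. By the isoperimetric inequality, $R\ge R_0$, with equality only if $U$ is a disk.

Let $d$ be the distance to $\partial\widetilde U$, so that $d\le R$ in $\widetilde U$. By the inequality of Sz.-Nagy \cite{SzN} (see also \cite{Ha}), the curve $\{x\in\widetilde U;\ d(x)=\delta\}$ has length at most $2\pi(R-\delta)$ for a.e. $\delta\in(0,R)$. Since $\varphi$ and $\ell$ are nonnegative, \eqref{test} and \eqref{ball} give
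$$T_H(U)\ge2\Phi(R)-\Phi(R)\ge\Phi(R_0),$$
and the last inequality is strict unless $U$ is a disk.

In general, $U$ has finitely many components, their closures are disjoint, and $T_H$ is additive over them. If there are at least two, with areas $|B_{r_i}|$, then $T_H(U)\ge\sum_i\Phi(r_i)>\Phi(R_0)$, because $\Phi(r)/|B_r|$ is decreasing.

\subsubsection*{Step 3: choice of the hull when $n\ge3$}

Let $K=U^0$, and define $R$ by $P(K)=S(R)$. By the isoperimetric inequality,
\begin{equation}\label{vol}
|B_{R_0}|=|U|\le|K|\le|B_R|.
\end{equation}
We use the weights $\varphi$ and $\ell$ associated with this value of $R$, and we set
\begin{equation}\label{defh}
\lambda=\frac{n-1}R,\qquad\sigma=2\sqrt{\frac\lambda m},\qquad h=\frac m2\,(1-\sigma)^+,\qquad J=\int_0^Re^{h\delta}\,\ell(R-\delta)\,d\delta.
\end{equation}

\begin{lem}\label{lemh}
Let $n\ge3$ and $R>0$. With the notation \eqref{defh},
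\begin{equation}\label{C1}
\ell+2h\varphi-2\varphi'\ge-\lambda\quad\hbox{in }[0,R],
\end{equation}
and, if $h>0$,
\begin{equation}\label{C2}
J\le2\varphi(R)+\frac\lambda h.
\end{equation}
\end{lem}

Let $E=U^h$ and $d=d_E$. By \eqref{mono} we have $U\subset E\subset K$, whence $P_0(E)=S(R)$. Set $D_0=P(E)-S(R)\ge0$. Since $K$ is a competitor for $P_h(U)$,
\begin{equation}\label{D0}
D_0\le h\,(|K|-|E|).
\end{equation}
Furthermore $E_\delta\subset K_\delta$. Propositions~\ref{progrowth} and~\ref{promink} therefore show that $d\le R$ and that
\begin{equation}\label{layers}
P(E_\delta)\le S(R-\delta)+D_0\,e^{h\delta}\quad\hbox{for }0\le\delta<R.
\end{equation}

\subsubsection*{Step 4: conclusion when $n\ge3$}

By \eqref{coarea}, \eqref{layers} and \eqref{ball},
$$\int_U\ell(R-d)\le\Phi(R)+D_0J-\int_{E\setminus U}\ell(R-d).$$
By Proposition~\ref{probdry} and \eqref{ball},
$$\int_{\partial U}\varphi(R-d)\ge\Phi(R)+D_0\,\varphi(R)+\int_{E\setminus U}(h\varphi-\varphi')(R-d).$$
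Inserting both estimates in \eqref{test}, we get
$$T_H(U)\ge\Phi(R)+D_0\big(2\varphi(R)-J\big)+\int_{E\setminus U}(\ell+2h\varphi-2\varphi')(R-d).$$
The last integral is at least $-\lambda(|E|-|U|)$, by \eqref{C1}. The middle term is at least $-\lambda(|K|-|E|)$. This follows from \eqref{C2} and \eqref{D0} if $h>0$, and from $D_0=0$ if $h=0$. Hence, by \eqref{vol},
$$T_H(U)\ge\Phi(R)-\lambda\big(|B_R|-|B_{R_0}|\big)=\Phi(R_0)+\int_{R_0}^R\big(\Phi'(r)-\lambda S(r)\big)\,dr.$$
The integrand is positive by \eqref{gbounds}, so $T_H(U)\ge\Phi(R_0)$. Equality forces $R=R_0$. In that case \eqref{vol} shows that $K$ is a ball and that $U=K$ up to a null set. Being of class $C^2$, the set $U$ is then a ball. This proves Theorem~\ref{thgeo}.

For $H(\xi)=\xi^2$ we have $\mathcal L[\phi]=\phi^2+|\nabla\phi|^2$. Optimizing over the multiples of $\phi$, and using density, we obtain $T_H(U)=T(U;1)$. Theorem~\ref{th4} follows for $b=1$, and then for all $b>0$ by dilation.\qed

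\subsection{Proofs of Lemmas~\ref{lemg} and~\ref{lemh}}\label{sec32}

By \eqref{hyp}, for $0<\xi\le1$ we have $m\xi\le H'(\xi)\le m$. Since $F(\xi)=\int_\xi^1H'$, it also follows from \eqref{hyp} that
\begin{equation}\label{Fbounds}
\frac m2\,(1-\xi^2)\le F(\xi)\le m\,(1-\xi)\qquad\hbox{and}\qquad F(\xi)\le\frac{H'(\xi)}{2\xi}\,(1-\xi^2).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemg}]
Write $\tau=(n-1)/r$. We have $g'(0)=1/n$. At a first zero of $g'$ we would have $g''=\tau g/r>0$, which is impossible. So $g'>0$ and $g>0$. Then $F(g)>0$ by \eqref{ode}, that is, $g<1$. The identity
$$\frac{g(r)}r=\int_0^1s^{n-1}F(g(sr))\,ds$$
shows that $g(r)/r$ is decreasing. Hence $\Phi$, which is a multiple of $r^{n-2}\cdot r/g(r)$, is increasing. The function $\Phi(r)/|B_r|=n/(rg(r))$ is decreasing.

Now let $n\ge3$. For $r\ge(n-1)/m$, put $y=\tau/m$ and $\underline g=1-y$. By \eqref{Fbounds},
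$$F(\underline g)-\tau\underline g\ge my-\frac{my^2}2-my(1-y)=\frac{my^2}2\ge\frac{my^2}{n-1}=\underline g'.$$
Since $\underline g=0<g$ at $r=(n-1)/m$, the comparison principle for ordinary differential equations gives $g\ge\underline g$. The first inequality of \eqref{gbounds} follows, as it is trivial for smaller $r$.

By \eqref{ode}, $\Phi'=S\,(2\tau g-F(g))/g^2$. So the second inequality of \eqref{gbounds} is equivalent to the positivity of
$$z=\tau g(2-g)-F(g).$$
As $r\to0$, we have $z\to(n-2)/n>0$. Consider a zero of $z$. There $g'=\tau g(1-g)$, and the last inequality of \eqref{Fbounds} gives $k(1-g)\ge2\tau g^2(2-g)/(1+g)$. Since $1/r\le\tau/2$, we obtain at this point
\begin{align*}
z'&=-\frac\tau r\,g(2-g)+\big(2\tau(1-g)+k\big)\,\tau g(1-g)\\
&\ge\tau^2g\Big(-\frac{2-g}2+2(1-g)^2+\frac{2g^2(2-g)}{1+g}\Big)=\tau^2g\,\frac{5g^2-5g+2}{2(1+g)}>0.
\end{align*}
Hence $z$ has no first zero, and $z>0$.
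\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemh}]
Taking $\xi=1$ in \eqref{legendre} gives $\ell\ge k\varphi^2$. Where $k\le2h$, inequality \eqref{C1} is obvious. Where $2h<k\le m$, we have
$$\ell+2h\varphi-2\varphi'\ge k\varphi^2-(k-2h)\varphi\ge-\frac{(k-2h)^2}{4k}\ge-\frac{(m-2h)^2}{4m}=-\frac m4\min(\sigma,1)^2\ge-\lambda.$$
This proves \eqref{C1}.

Assume now that $h>0$, that is, $0<\sigma<1$. By \eqref{Fbounds}, $F(g)+kg\le m$. Let $\bar k$ be the mean value of $k$ over $(0,R)$. As $k$ is nondecreasing, $\int_{R-\delta}^Rk\ge\bar k\delta$. Therefore
\begin{equation}\label{ldecay}
\ell(R-\delta)\le m\,\varphi(R)^2\,e^{-\bar k\delta}.
\end{equation}
We have $k\ge mg$ and $(n-1)/m=\sigma^2R/4$. So \eqref{gbounds} gives
$$\bar k\ge\frac mR\int_{\sigma^2R/4}^R\Big(1-\frac{\sigma^2R}{4r}\Big)dr=m\Big(1-\frac{\sigma^2}4-\frac{\sigma^2}2\log\frac2\sigma\Big).$$
Since $\sigma\log(2/\sigma)\le2/e<3/4$, it follows that
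$$\bar k-h\ge\frac m2\,\theta,\qquad\hbox{where }\theta=1+\frac\sigma4-\frac{\sigma^2}2\ge\frac34.$$
Together with \eqref{ldecay}, this yields $J\le2\varphi(R)^2/\theta$. On the other hand, by \eqref{gbounds} and \eqref{defh},
$$\varphi(R)=\frac1{g(R)}\le\frac1{1-\sigma^2/4}\le Y:=1+\frac{\sigma^2}3,\qquad\frac\lambda h=\frac{\sigma^2}{2(1-\sigma)}.$$
If $\varphi(R)\le\theta$, then $J\le2\varphi(R)$ and \eqref{C2} holds. Otherwise
$$J-2\varphi(R)\le\frac{2Y(Y-\theta)}\theta=\frac{Y\sigma(10\sigma-3)}{6\theta}.$$
The right-hand side is at most $\lambda/h$ if and only if $Y(1-\sigma)(10\sigma-3)\le3\sigma\theta$. This last inequality holds, because
$$3\sigma\theta-Y(1-\sigma)(10\sigma-3)=\frac{(3-5\sigma)^2}3+\frac{\sigma^2}{12}\,\big(40\sigma^2-70\sigma+41\big)$$
and the quadratic polynomial in the last factor has negative discriminant.
\end{proof}

\section{Proofs of the comparison results}\label{sec4}

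\subsection{Proof of Theorem~\ref{th2}}

Let $\xi_0>0$ be such that $H(\xi_0)=f$. Replacing $u(x)$ by $f\xi_0^{-2}\,u(\xi_0x/f)$ and $H(\xi)$ by $H(\xi_0\xi)/f$, we may assume that $f=H(1)=1$. Write $\Omega^*=B_R$ and $\Pi(r)=\int_0^rg$, so that $v(x)=\Pi(R)-\Pi(|x|)$.

\subsubsection*{Step 1: smooth subsolutions in $\R^n$}

Let $w$ be the extension of $u^+$ by zero, and let $0\le\zeta\in C^\infty_c(\R^n)$. We use $\zeta\min(u^+/\eps,1)$ as a test function, discard the nonnegative term $\eps^{-1}\int_{\{0<u<\eps\}}\zeta\,|\nabla u|^2$, and let $\eps\to0$. Since $H(0)=0$, this shows that $-\Delta w+H(|\nabla w|)\le1$ in $\mathcal D'(\R^n)$. The function $p\mapsto H(|p|)$ is convex on $\R^n$. By Jensen's inequality, the mollifications $w_\eps\in C^\infty_c(\R^n)$ satisfy the same inequality pointwise.

\subsubsection*{Step 2: a differential inequality for the level sets}

For $0<t<\max w_\eps$, define $r_\eps(t)>0$ by $|\{w_\eps>t\}|=|B_{r_\eps(t)}|$. By Sard's theorem, almost every such $t$ is a regular value of $w_\eps$. For these $t$ we apply Lemma~\ref{lempicone} and Theorem~\ref{thgeo} with $U=\{w_\eps>t\}$ and $X=-\nabla w_\eps$. We obtain
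$$-S(r_\eps(t))\,r_\eps'(t)=\int_{\{w_\eps=t\}}\frac1{|\nabla w_\eps|}\ge\Phi(r_\eps(t))=\frac{S(r_\eps(t))}{g(r_\eps(t))}.$$
Thus the nonincreasing function $\Pi\circ r_\eps$ has derivative at most $-1$ almost everywhere. Consequently,
$$t-s\le\Pi(r_\eps(s))-\Pi(r_\eps(t))\quad\hbox{for }0<s<t<\max w_\eps.$$

\subsubsection*{Step 3: passage to the limit}

Define $r(t)$ by $|\{w>t\}|=|B_{r(t)}|$, so that $r(0)\le R$. Since $w_\eps\to w$ in $L^2(\R^n)$, we have $r_\eps(t)\to r(t)$ for all but countably many $t\in(0,\operatorname{ess\,sup}w)$. As $r$ is right-continuous,
\begin{equation}\label{twolevels}
t-s\le\Pi(r(s))-\Pi(r(t))\quad\hbox{for }0\le s<t<\operatorname{ess\,sup}w.
\end{equation}
If $0<t<u^*(x)$, then $r(t)\ge|x|$, and \eqref{twolevels} with $s=0$ gives $t\le v(x)$. Hence $u^*\le v$.

Similarly, let $|x|<|x'|<R$. If $u^*(x')<s<t<u^*(x)$, then $r(t)\ge|x|$ and $r(s)\le|x'|$. So \eqref{twolevels} yields
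\begin{equation}\label{incr}
0\le u^*(x)-u^*(x')\le v(x)-v(x').
\end{equation}
This gives the Lipschitz continuity of $u^*$ and the bound on its gradient.\qed

\subsection{Proofs of Theorems~\ref{th1} and~\ref{th3}}

\begin{proof}[Proof of Theorem~\ref{th1}]
Testing with truncations of $(u-f/b)^+$ shows that $u\le f/b$. Fix $f_1>f$, and set
$$\psi=-\log\Big(1-\frac{b\,u}{f_1}\Big)\in H^1_0(\Omega).$$
The function $u$ is also a subsolution of \eqref{eq1} with $f_1$ in place of $f$. Using test functions of the form $\zeta e^{\psi}$, we see that $\psi$ is a subsolution of
$$-\Delta\psi+|\nabla\psi|^2+a|\nabla\psi|=b.$$
The Hamiltonian $\xi^2+a\xi$ satisfies \eqref{hyp}. By Theorem~\ref{th2}, $\psi^*\le\Psi$, where $\Psi$ is the radial solution of this equation in $\Omega^*$. The same change of unknown gives $v=(f/b)(1-e^{-\Psi})$. Hence
$$u^*=\frac{f_1}b\,\big(1-e^{-\psi^*}\big)\le\frac{f_1}f\,v,$$
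and it remains to let $f_1\to f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Consider first equation \eqref{eq2}, normalized as above. Lemma~\ref{lempicone} applies in $\Omega$ to $X=-\nabla u$. Together with Theorem~\ref{thgeo}, it gives $\int_{\partial\Omega}|\nabla u|^{-1}>\Phi(R)$.

We have $u\in C^1(\overline\Omega)$, $u>0$ in $\Omega$, and $\nabla u\ne0$ on $\partial\Omega$. So $r$ is of class $C^1$ on some interval $[0,t_0]$, with $r(0)=R$ and $-S(R)\,r'(0)=\int_{\partial\Omega}|\nabla u|^{-1}$. After decreasing $t_0$, there is $\gamma\in(0,1)$ such that $(\Pi\circ r)'\le-1/\gamma$ on $[0,t_0]$. Hence $u^*(x)\le\gamma\,v(x)$ for $|x|\ge r(t_0)$. For $|x|\le r(t_0)$, inequality \eqref{incr} shows that $v-u^*$ is bounded below by a positive constant, while $u^*\le v(0)$. The conclusion follows.

For equation \eqref{eq1}, Theorem~\ref{th1} gives $u\le v(0)<f/b$. We may therefore take $f_1=f$ in the definition of $\psi$. The first part of the proof yields $(1+\eta')\psi^*\le\Psi$ for some $\eta'>0$. The ratio $(1-e^{-(1+\eta')s})/(1-e^{-s})$ is bounded below by some $1+\eta>1$ for $0<s\le\Psi(0)$. Hence $(1+\eta)\,u^*\le v$.
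\end{proof}

\section{Appendix: variable coefficients and variable sources}

\begin{proof}[Proof of Proposition~\ref{pro1}]
Write $\Omega^*=B_R$. In both cases $u$ and $v$ are radial, positive in $B_R$, and of class $C^1$ up to the boundary, with negative radial derivatives on $\partial B_R$. So $u^*=u$ near $\partial B_R$, and it suffices to show that $|u'(R)|>|v'(R)|$.

(i) Since $\nabla v\ne0$ away from the origin and $\Lambda\not\equiv1$,
$$\int_{B_R}u=\max_{\zeta\in H^1_0(B_R)}\int_{B_R}\big(2\zeta-\Lambda|\nabla\zeta|^2-b\zeta^2\big)<\max_{\zeta\in H^1_0(B_R)}\int_{B_R}\big(2\zeta-|\nabla\zeta|^2-b\zeta^2\big)=\int_{B_R}v.$$
Integrating the two equations gives
$$S(R)\,|u'(R)|=|B_R|-b\int_{B_R}u>|B_R|-b\int_{B_R}v=S(R)\,|v'(R)|.$$

(ii) Let $W$ solve $\Delta W=bW$ in $B_R$ with $W=1$ on $\partial B_R$. This function is radial and strictly increasing in $|x|$. By Green's formula and the Hardy--Littlewood inequality, which is strict because $f\not\equiv f^*$,
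$$S(R)\,|u'(R)|=\int_{B_R}fW>\int_{B_R}f^*W=S(R)\,|v'(R)|.\qedhere$$
\end{proof}

\end{document}
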